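\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[T1]{fontenc}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\Ab}{\mathbf{Ab}}
\newcommand{\ii}{\mathrm{i}}
\DeclareMathOperator{\Var}{\mathbf{Var}}
\DeclareMathOperator{\Tr}{Tr}

\title{Two Deviations Suffice for Rank 1 Matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the optimal constant in the matrix discrepancy theorem of Kyng, Luh and Song. Let $\xi_1,\dots,\xi_n$ be independent real random variables with finite variance, let $u_1,\dots,u_n\in\C^m$, and put
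$$
\sigma^2=\Big\|\sum_{i=1}^n\Var[\xi_i](u_iu_i^*)^2\Big\|.
$$
We show that each $\xi_i$ has a point $\eps_i$ in its support such that
$$
\Big\|\sum_{i=1}^n(\eps_i-\E[\xi_i])\,u_iu_i^*\Big\|\le 2\sigma .
$$
No smaller constant is possible. This also gives the optimal constants in Weaver's form of the Kadison--Singer theorem and in the Lyapunov-type theorem of Akemann and Weaver. The bound extends to Hermitian matrices $A_i$ of any rank, with $\Tr|A_i|\cdot|A_i|$ in place of $(u_iu_i^*)^2$. The main new tool is a set of Hodge--Riemann relations for mixed characteristic polynomials.
\end{abstract}

\section{Introduction}

A recurring theme in discrepancy theory is that the best choice of signs beats a random choice by a logarithmic factor. Spencer's theorem on set systems \cite{Spe85} is the classical example. For Hermitian $m\times m$ matrices $A_1,\dots,A_n$, random signs give $\|\sum_i\eps_iA_i\|=O(\sqrt{\log m})\,\|\sum_iA_i^2\|^{1/2}$ \cite{Tro12}. Marcus, Spielman and Srivastava removed the logarithm for rank 1 matrices that sum to the identity. This proved Weaver's conjecture \cite{Wea04} and solved the Kadison--Singer problem.

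\begin{theorem}[\cite{MSS15}]\label{thm:MSS}
There is a constant $c$ with the following property. If $u_1,\dots,u_n\in\C^m$ satisfy $\sum_iu_iu_i^*=I$ and $\|u_i\|^2\le\delta$ for all $i$, then $\|\sum_i\eps_iu_iu_i^*\|\le c\sqrt\delta$ for some signs $\eps_i\in\{\pm1\}$.
\end{theorem}

Kyng, Luh and Song replaced $\delta$ by the matrix variance and allowed biased choices.

\begin{theorem}[\cite{KLS20}]\label{thm:KLS}
Let $\xi_1,\dots,\xi_n$ be independent real random variables with finite support, let $u_1,\dots,u_n\in\C^m$, and put $\sigma^2=\|\sum_i\Var[\xi_i](u_iu_i^*)^2\|$. Then some outcomes $\eps_i$ of the $\xi_i$ satisfy
$\|\sum_i(\eps_i-\E[\xi_i])u_iu_i^*\|\le C\sigma$ with $C=4$.
\end{theorem}

For uniform signs in the setting of Theorem~\ref{thm:MSS} we have $\sigma^2\le\delta$. The best constants therefore satisfy $c\le C$. Bownik, Casazza, Marcus and Speegle \cite{BCMS19} proved the bound $\sqrt{8\delta(1-2\delta)}$ in Theorem~\ref{thm:MSS} for $\delta\le1/4$. Xie, Xu and Zhu \cite{XXZ} showed that $\sqrt2\le C\le3$. Polynomial-time algorithms with larger constants appeared in 2026 \cite{EJ26,Kat26,JSS26}. The best estimate we know of is $2\le c\le2.176$, announced by Song and Yue \cite{SY26}; we know this work through the account in \cite{Vag26}. We prove that $c=C=2$.

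Throughout, an \emph{outcome} of a random variable is a point of its support.

\begin{theorem}[Main Theorem]\label{thm:main}
Let $\xi_1,\dots,\xi_n$ be independent real random variables with finite variance, let $u_1,\dots,u_n\in\C^m$, and put
$$
\sigma^2=\Big\|\sum_{i=1}^n\Var[\xi_i](u_iu_i^*)^2\Big\|.
$$
Then there are outcomes $\eps_i$ of the $\xi_i$ such that
$$
\Big\|\sum_{i=1}^n\E[\xi_i]u_iu_i^*-\sum_{i=1}^n\eps_iu_iu_i^*\Big\|\le2\sigma .
$$
The constant $2$ cannot be lowered, even for uniform signs and real vectors.
\end{theorem}

The constant remains optimal for short vectors. Let $W(\delta)$ be the supremum of $\min_{\eps\in\{\pm1\}^n}\|\sum_i\eps_iu_iu_i^*\|$ over all systems as in Theorem~\ref{thm:MSS}.

\begin{corollary}\label{cor:weaver}
We have $W(\delta)\le2\sqrt\delta$ for all $\delta>0$, and $W(\delta)=2\sqrt\delta-O(\delta)$ as $\delta\to0$.
\end{corollary}

The lower bound $c\ge2$ is due to Song and Yue. To keep the paper self-contained we give a short example in Section~\ref{sec:lower}. Our contribution is the matching upper bound. We do not determine $W(\delta)$ for fixed $\delta$, and our proof does not give a polynomial-time algorithm.

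\paragraph{Matrices of Higher Rank.}
We deduce Theorem~\ref{thm:main} from an inequality in the positive semidefinite (PSD) order that needs no assumption on rank or size. For a Hermitian matrix $H$, let $H^+,H^-\succeq0$ be its positive and negative parts, so that $H=H^+-H^-$ and $|H|=H^++H^-$.

\begin{theorem}\label{thm:order}
Let $\xi_1,\dots,\xi_n$ be as in Theorem~\ref{thm:main}, and let $H_1,\dots,H_n$ be Hermitian $d\times d$ matrices. Put
\begin{equation}\label{eq:K}
K=\sum_{i=1}^n\Var[\xi_i]\big(\Tr(H_i^-)\,H_i^++\Tr(H_i^+)\,H_i^-\big).
\end{equation}
Then there are outcomes $\eps_i$ such that $\sum_i(\eps_i-\E[\xi_i])H_i\prec I+K$.
\end{theorem}

\begin{corollary}\label{cor:rank}
Let $\xi_1,\dots,\xi_n$ be as in Theorem~\ref{thm:main}, and let $A_1,\dots,A_n$ be complex matrices of a common size, not necessarily square. Let $\|A_i\|_1$ denote the trace norm, and put
$$
\sigma_1^2=\Big\|\sum_i\Var[\xi_i]\,\|A_i\|_1\,(A_iA_i^*)^{1/2}\Big\|,\qquad
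\sigma_2^2=\Big\|\sum_i\Var[\xi_i]\,\|A_i\|_1\,(A_i^*A_i)^{1/2}\Big\|.
$$
Then some outcomes satisfy $\|\sum_i(\eps_i-\E[\xi_i])A_i\|\le\sigma_1+\sigma_2$. For Hermitian $A_i$ this bound equals $2\,\|\sum_i\Var[\xi_i]\Tr|A_i|\cdot|A_i|\|^{1/2}$.
\end{corollary}

For PSD matrices, Bownik \cite{Bow26} proved such a bound with constant $4$ and with the additional term $\max_i\Var[\xi_i]\Tr(A_i)^2$ in the variance parameter. Jadbabaie, Saberi and Sra \cite{JSS26} round fractional signings in polynomial time with error $3.37\,\|\sum_i\Tr(A_i)A_i\|^{1/2}$. In general $\Tr|A_i|\cdot|A_i|$ cannot be replaced by $A_i^2$ \cite{XXZ}.

\paragraph{Approximate Lyapunov Theorems.}
Akemann and Weaver \cite{AW14} proved the rank 1 case of the next statement with the bound $O(\delta^{1/8})$. This was improved to $2\sqrt\delta$ in \cite{KLS20} and to $\frac32\sqrt\delta$ in \cite{XXZ}. The bound $2\sqrt\delta$ was extended to all ranks in \cite{Bow26}.

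\begin{corollary}\label{cor:lyapunov}
Let $A_1,\dots,A_n$ be PSD matrices with $\sum_iA_i\preceq I$ and $\Tr A_i\le\delta$ for all $i$. For any $t_1,\dots,t_n\in[0,1]$ there is a set $S\subseteq\{1,\dots,n\}$ such that
$$
\Big\|\sum_{i\in S}A_i-\sum_{i=1}^nt_iA_i\Big\|\le\sqrt\delta .
$$
The constant $1$ in front of $\sqrt\delta$ is optimal.
\end{corollary}

To see this, apply Corollary~\ref{cor:rank} to $\{0,1\}$-valued variables with means $t_i$, whose variances are at most $1/4$. Optimality follows from Corollary~\ref{cor:weaver} on taking all $t_i=1/2$.

\subsection{Our techniques}

We use the polynomial of \cite{KLS20}, the expectation of a product of two determinants. It is a translate of a mixed characteristic polynomial in the sense of \cite{MSS15}. What changes is the way we bound its largest root: we do not use the barrier method.

We regard the polynomial as a function $F(M)$ of a Hermitian matrix and study its logarithmic gradient $G=\nabla\log F$. A similar matrix-valued ratio is used by Lin and Zhou \cite{LZ26} for graph signings. We prove that above the roots of $F$,
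\begin{equation}\label{eq:dyson}
M\preceq G^{-1}+\eta(G),
\end{equation}
where $\eta$ is a positive linear map that records the variances. With equality, \eqref{eq:dyson} is the equation for the resolvent of a matrix-valued semicircular element; see \cite{Leh99,HT05}. The algorithms of \cite{EJ26,Kat26,JSS26} use potentials built on the same expression. From \eqref{eq:dyson}, the bound $2\sigma$ follows by a short continuity argument.

To prove \eqref{eq:dyson}, we write $F$ as an integral in an exterior algebra and integrate by parts, in the manner of the Schwinger--Dyson equations of random matrix theory. The difference between the two sides is then the square of a certain element under an indefinite Hermitian form. Its sign is a Hodge--Riemann relation in bidegree $(2,1)$.

The known mixed Hodge--Riemann relations for constant forms \cite{Tim98} concern products of positive $(1,1)$-forms; see \cite{Huh18} for a survey with combinatorial applications. We need them for products of factors $1-\omega$ with $\omega$ positive, and we prove that they hold everywhere above the roots. As usual in Hodge theory, we follow a signature along a path of nondegenerate forms. The new step is Lemma~\ref{lem:step}, which supplies the nondegeneracy.

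The proof of Theorem~\ref{thm:main} uses only linear algebra and connectedness. Real stability is needed just once, for matrices of higher rank, in Appendix~\ref{sec:appendix}.

\section{Preliminaries}

For a polynomial $F$ on the real vector space of Hermitian $d\times d$ matrices, $\partial_NF$ is its derivative in the direction $N$. For $u\in\C^d$ we abbreviate $\partial_u=\partial_{uu^*}$.

\subsection{Exterior Algebra}

Let $\Lambda=\bigoplus_{p,q}\Lambda^{p,q}$ be the complex exterior algebra on $dz_1,\dots,dz_d,d\bar z_1,\dots,d\bar z_d$. The monomials in $\Lambda^{p,q}$ have $p$ factors $dz$ and $q$ factors $d\bar z$. We write products by juxtaposition. Conjugation is the antilinear algebra automorphism exchanging $dz_a$ and $d\bar z_a$, and a form is \emph{real} if conjugation fixes it.

Put $\nu_a=\ii\,dz_a\,d\bar z_a$, and let $\int\alpha$ be the coefficient of $\nu_1\cdots\nu_d$ in $\alpha$. For $u\in\C^d$ and Hermitian $M$, define
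$$
\theta_u=\sum_au_a\,dz_a,\qquad
\omega_M=\ii\sum_{a,b}M_{ab}\,dz_a\,d\bar z_b,\qquad
\omega_u=\omega_{uu^*}=\ii\,\theta_u\bar\theta_u .
$$
The forms $\omega_M$ are real and central, and
\begin{equation}\label{eq:basic}
\omega_u^2=0,\qquad \int e^{\omega_M}=\det M,\qquad \partial_Ne^{\omega_M}=\omega_Ne^{\omega_M}.
\end{equation}

\subsection{Admissible Polynomials}

\begin{definition}
A form $\Theta$ is \emph{admissible} if $\Theta=e^{\omega_B}\prod_{j=1}^s(1-\omega_{N_j})$ with $B$ Hermitian and $N_1,\dots,N_s$ PSD. The associated \emph{admissible polynomial} is
$$
F(M)=\int e^{\omega_M}\Theta=\prod_{j=1}^s(1-\partial_{N_j})\det(M+B).
$$
We write $\Omega_M=e^{\omega_M}\Theta$.
\end{definition}

When $B=0$, the restriction $F(xI)$ is the mixed characteristic polynomial of $N_1,\dots,N_s$. By \eqref{eq:basic}, applying $\partial_N$ to $F$ corresponds to multiplying $\Theta$ by $\omega_N$. In particular,
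\begin{equation}\label{eq:affine}
\Omega_{M-tuu^*}=\Omega_M(1-t\omega_u),\qquad F(M-tuu^*)=F(M)-t\,\partial_uF(M).
\end{equation}
Also $F$ equals $\det$ plus terms of lower degree, so $F(xI)>0$ for large $x$.

\begin{definition}
We let $\Ab_F$ be the connected component of $\{M:F(M)\ne0\}$ that contains $xI$ for all large $x$. Its points are said to be \emph{above the roots} of $F$.
\end{definition}

The set $\Ab_F$ is open. The polynomial $F$ is positive on it and vanishes on its boundary. For example, $\Ab_{\det}$ is the cone of positive definite matrices.

For fixed $M$ and large $x$, the polynomial $F$ is positive on the segment from $xI$ to $xI+M$, so $xI+M\in\Ab_F$. It follows that translating the argument of $F$ translates $\Ab_F$ accordingly.

\begin{fact}\label{fact:nest}
If $F$ and $F'$ are admissible and $F'\le0$ on the boundary of $\Ab_F$, then $\Ab_{F'}\subseteq\Ab_F$.
\end{fact}

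Indeed, $\Ab_{F'}$ is connected, meets $\Ab_F$, and misses the boundary of $\Ab_F$.

For $M\in\Ab_F$, we define the Hermitian matrix $G=G(M)$ by
$$
\Tr(GN)=\frac{\partial_NF(M)}{F(M)}\qquad\text{for all Hermitian }N .
$$

\section{Expected Characteristic Polynomial}

\begin{lemma}\label{lem:pairs}
Let $F$ be admissible, and let $u,v\in\C^d$. Then $(1-\partial_u\partial_v)F$ is admissible. If $A=\sum_ka_ka_k^*$, $B=\sum_lb_lb_l^*$ and $t\ge0$, then
$$
e^{-t\partial_A\partial_B}F=\prod_{k,l}(1-t\,\partial_{a_k}\partial_{b_l})F,
$$
and this polynomial is admissible too.
\end{lemma}

\begin{proof}
For $N=uu^*+vv^*$ we have $\omega_N^2=2\omega_u\omega_v$ and $\omega_N^3=0$. Hence
$1-\omega_u\omega_v=e^{\omega_N}(1-\omega_N)$, which gives the first claim. For the second, expand $\omega_A\omega_B=\sum_{k,l}\omega_{a_k}\omega_{b_l}$. The terms commute and each has square zero.
\end{proof}

In the setting of Theorem~\ref{thm:order}, put $\mu_i=\E[\xi_i]$ and $\tau_i^2=\Var[\xi_i]$ with $\tau_i\ge0$. Define the admissible polynomials
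\begin{equation}\label{eq:Fk}
F_k=\prod_{i=k+1}^n\exp\big(-\tau_i^2\,\partial_{H_i^+}\partial_{H_i^-}\big)\det,\qquad 0\le k\le n .
\end{equation}
Thus $F_n=\det$.

When each $H_i^\pm$ has rank at most one, these are expected determinants. Indeed, if $H=uu^*-vv^*$, then \eqref{eq:affine} gives
\begin{equation}\label{eq:quadratic}
F(M-sH)=F(M)-s\,\partial_HF(M)-s^2\,\partial_u\partial_vF(M).
\end{equation}
So for a random variable $\zeta$ with mean zero and variance $\tau^2$,
\begin{equation}\label{eq:expected}
\E\,F(M-\zeta H)=(1-\tau^2\partial_u\partial_v)F(M).
\end{equation}
In particular, for $H_i=u_iu_i^*\oplus(-u_iu_i^*)$ we recover the polynomial of \cite{KLS20}:
\begin{equation}\label{eq:KLSpoly}
F_0(xI)=\E\det\Big(x^2I-\Big(\sum_i(\xi_i-\mu_i)u_iu_i^*\Big)^2\Big).
\end{equation}

\section{Hodge--Riemann Relations}

Consider the increasing sequence of spaces
$$
\V_k=\bigoplus_{j=0}^k\Lambda^{j+1,j}\qquad(k\ge0).
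$$
Put $\V_k=0$ for $k<0$, and $\V=\V_{d-1}$, which contains all the others. A real form $\Omega\in\bigoplus_j\Lambda^{j,j}$ defines
$$
Q_\Omega(\alpha,\beta)=\ii\int\alpha\bar\beta\,\Omega,\qquad\alpha,\beta\in\V .
$$
This form is Hermitian, because elements of $\V$ have odd degree and so anticommute.

\begin{definition}
We say that $\Omega$ has the \emph{Hodge--Riemann property}, or \emph{is HR}, if the following hold for every $k\ge0$.
\begin{itemize}
\item The restriction of $Q_\Omega$ to $\V_k$ is nondegenerate.
\item The form $(-1)^kQ_\Omega$ is positive definite on the $Q_\Omega$-orthogonal complement $P_k$ of $\V_{k-1}$ in $\V_k$.
\end{itemize}
\end{definition}

In this case $\V_k=P_0\oplus\dots\oplus P_k$. Given nondegeneracy, the second condition depends only on the signatures of $Q_\Omega$ on the spaces $\V_k$. The HR property is therefore preserved along any continuous path of forms $\Omega$ on which all these restrictions stay nondegenerate.

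\begin{lemma}\label{lem:base}
If $M\succ0$, then $e^{\omega_M}$ is HR.
\end{lemma}

\begin{proof}
The substitution $\theta_u\mapsto\theta_{M^{1/2}u}$ and its conjugate define an automorphism of $\Lambda$. It preserves bidegrees, sends $\omega_I$ to $\omega_M$, and multiplies $\int$ by $\det M>0$. So we may take $M=I$, and then $e^{\omega_M}=\prod_a(1+\nu_a)$.

For disjoint sets $R,S,T\subseteq\{1,\dots,d\}$ with $|R|=|S|+1$, let
$$
\alpha_{R,S,T}=dz_R\,d\bar z_S\prod_{a\in T}(1-\nu_a).
$$
Those with $|S|+|T|\le k$ form a basis of $\V_k$.

We compute the pairing of $\alpha_{R,S,T}$ with $\alpha_{R',S',T'}$. Comparing the numbers of factors $dz_a$ and $d\bar z_a$ shows that it vanishes unless $R=R'$ and $S=S'$. For $b\ne c$ we have $(dz_b\,d\bar z_c)\overline{(dz_b\,d\bar z_c)}=-\nu_b\nu_c$, so
$$
\ii\,(dz_R\,d\bar z_S)\overline{(dz_R\,d\bar z_S)}=(-1)^{|S|}\prod_{a\in R\cup S}\nu_a .
$$
Each remaining index $a$ contributes the coefficient of $\nu_a$ in $(1+\nu_a)(1-\nu_a)^r$, where $r$ counts how many of $T,T'$ contain $a$. This coefficient is $1-r$. Hence the basis is orthogonal, and $\alpha_{R,S,T}$ pairs with itself to $(-1)^{|S|+|T|}$.
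\end{proof}

Now fix an HR form $\Omega$ and write $Q=Q_\Omega$. Give $\V$ the inner product $\langle\cdot,\cdot\rangle$ that equals $(-1)^kQ$ on $P_k$ and makes the spaces $P_k$ mutually orthogonal.

For Hermitian $N$, let $L_N$ be multiplication by $\omega_N$ on $\V$. It maps $\V_k$ into $\V_{k+1}$ and is self-adjoint for $Q$. Hence $L_NP_k$ is $Q$-orthogonal to $\V_{k-2}$, and we can write
$$
L_N=L_N^\uparrow+L_N^0+L_N^\downarrow,
$$
where the three terms map $P_k$ into $P_{k+1}$, $P_k$ and $P_{k-1}$ respectively. Each term is linear in $N$. Since the sign of $Q$ alternates with $k$, for the inner product $\langle\cdot,\cdot\rangle$
\begin{equation}\label{eq:skew}
L_N^0\ \text{is self-adjoint},\qquad L_N^\uparrow+L_N^\downarrow\ \text{is skew-adjoint}.
\end{equation}
We also have
\begin{equation}\label{eq:twist}
Q_{\Omega(1-t\omega_N)}(\alpha,\beta)=Q\big((1-tL_N)\alpha,\beta\big).
\end{equation}

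The next lemma is the heart of the proof. Part (a) says that $L_N^0$ controls the HR property of $\Omega(1-\omega_N)$. Part (b) is a converse for rank 1 matrices. Since $L_N^0$ is linear in $N$, the two parts together let us pass from rank 1 to any rank.

\begin{lemma}\label{lem:step}
Let $\Omega$ be HR.
\begin{enumerate}
\item[(a)] If $L_N^0\prec I$, then $\Omega(1-\omega_N)$ is HR.
\item[(b)] Let $u\in\C^d$ and $\phi>0$. If $\Omega(1-t\omega_u)$ is HR for every $t\in(-\infty,1/\phi)$, then $L^0_{uu^*}\preceq\phi I$.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $t\in[0,1]$, and suppose that $\alpha\in\V_k$ lies in the kernel of the restriction of \eqref{eq:twist} to $\V_k$. Then $(1-tL_N)\alpha\in\bigoplus_{j>k}P_j$. By \eqref{eq:skew},
$$
0=\operatorname{Re}\langle(1-tL_N)\alpha,\alpha\rangle=\langle\alpha,\alpha\rangle-t\langle L_N^0\alpha,\alpha\rangle,
$$
so $\alpha=0$. All restrictions are therefore nondegenerate along the path $\Omega(1-t\omega_N)$, and the HR property persists up to $t=1$.

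(b) Write $L=L_{uu^*}$, so that $L^2=0$. The parts of $L^2$ that lower the index $k$ by two and by one give
$$
(L^\downarrow)^2=0,\qquad L^0L^\downarrow=-L^\downarrow L^0 .
$$
If the claim fails, there is a nonzero $\alpha$ in some $P_k$ with $L^0\alpha=\lambda\alpha$ and $\lambda>\phi$. Put $\beta=L^\downarrow\alpha\in\V_{k-1}$. Then $L^\downarrow\beta=0$ and $L^0\beta=-\lambda\beta$, so
$$
(1+\lambda^{-1}L)\beta=\lambda^{-1}L^\uparrow\beta\in P_k .
$$
Thus $\beta$ lies in the kernel of \eqref{eq:twist} on $\V_{k-1}$ for $t=-1/\lambda$. The hypothesis forces $\beta=0$. But then
$$
(1-\lambda^{-1}L)\alpha=-\lambda^{-1}L^\uparrow\alpha\in P_{k+1},
$$
so $\alpha$ lies in the kernel of \eqref{eq:twist} on $\V_k$ for $t=1/\lambda<1/\phi$. This contradicts the hypothesis.
\end{proof}

\begin{proposition}\label{prop:HR}
Let $\Theta$ be admissible, with polynomial $F$. Then $\Omega_M=e^{\omega_M}\Theta$ is HR for every $M\in\Ab_F$.
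\end{proposition}

\begin{proof}
By translation we may assume that $\Theta=\prod_{j=1}^s(1-\omega_{N_j})$. We use induction on $s$. The case $s=0$ is Lemma~\ref{lem:base}. Assume the statement for $\Theta$, and let $N\succeq0$. We prove it for $\Theta(1-\omega_N)$, whose polynomial is $F'=F-\partial_NF$.

Let $M\in\Ab_F$ and $u\ne0$. Since $\theta_u\in P_0$, the induction hypothesis gives
\begin{equation}\label{eq:positive}
\partial_uF(M)=Q_{\Omega_M}(\theta_u,\theta_u)>0 .
\end{equation}
So $\phi=u^*G(M)u$ is positive. By \eqref{eq:affine}, $F(M-tuu^*)=(1-t\phi)F(M)$, and hence the whole ray $\{M-tuu^*:t<1/\phi\}$ lies in $\Ab_F$. By the induction hypothesis again, $\Omega_M(1-t\omega_u)$ is HR for all $t<1/\phi$. Lemma~\ref{lem:step}(b), applied to $\Omega_M$, gives $L^0_{uu^*}\preceq(u^*G(M)u)\,I$. Summing over a decomposition of $N$ into rank 1 PSD matrices, we obtain
\begin{equation}\label{eq:L0}
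L_N^0\preceq\frac{\partial_NF(M)}{F(M)}\,I\qquad\text{for every }M\in\Ab_F .
\end{equation}

By \eqref{eq:positive}, $\partial_NF\ge0$ on the closure of $\Ab_F$. So $F'\le0$ on the boundary of $\Ab_F$, and Fact~\ref{fact:nest} gives $\Ab_{F'}\subseteq\Ab_F$. Now let $M\in\Ab_{F'}$. Then $\Omega_M$ is HR, and $F'(M)>0$ says that $\partial_NF(M)/F(M)<1$. By \eqref{eq:L0} and Lemma~\ref{lem:step}(a), $\Omega_M(1-\omega_N)$ is HR.
\end{proof}

\begin{corollary}\label{cor:mono}
Let $F$ be admissible, let $M\in\Ab_F$, and let $u,v\in\C^d$.
\begin{enumerate}
\item[(a)] $G(M)\succ0$, and $M+N\in\Ab_F$ for every $N\succeq0$.
\item[(b)] $\partial_u\partial_vF(M)\ge0$.
\item[(c)] $\Ab_{F'}\subseteq\Ab_F$ for $F'=e^{-t\partial_A\partial_B}F$, whenever $A,B\succeq0$ and $t\ge0$.
\end{enumerate}
\end{corollary}

\begin{proof}
The first claim in (a) is \eqref{eq:positive}. The second follows from \eqref{eq:affine} by adding one rank 1 matrix at a time.

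By (a), $\partial_uF(M)+s\,\partial_u\partial_vF(M)=\partial_uF(M+svv^*)\ge0$ for all $s\ge0$. Letting $s\to\infty$ gives (b).

By (b), $(1-\partial_u\partial_v)F\le0$ on the boundary of $\Ab_F$. So (c) follows from Fact~\ref{fact:nest}, applied to one factor of Lemma~\ref{lem:pairs} at a time.
\end{proof}

\section{Choosing the Outcomes}

The next lemma plays the role of the interlacing argument in \cite{MSS15,KLS20}.

\begin{lemma}\label{lem:round}
Let $F$ be admissible and $H$ Hermitian, and let $\zeta$ be a real random variable with mean zero and variance $\tau^2$. Suppose that $M$ is above the roots of $\exp(-\tau^2\partial_{H^+}\partial_{H^-})F$. Then $M-sH\in\Ab_F$ for some outcome $s$ of $\zeta$.
\end{lemma}

\begin{proof}
We treat here the case $H^+=uu^*$ and $H^-=vv^*$, which is all that Theorem~\ref{thm:main} requires. The general case is proved in Appendix~\ref{sec:appendix}.

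By Corollary~\ref{cor:mono}(c), $M\in\Ab_F$. The function $f(s)=F(M-sH)$ is therefore positive at $0$, and it is concave by \eqref{eq:quadratic} and Corollary~\ref{cor:mono}(b). By \eqref{eq:expected}, $\E f(\zeta)>0$, so $f(s)>0$ for some outcome $s$. By concavity $f$ is positive between $0$ and $s$. Hence $M-sH\in\Ab_F$.
\end{proof}

\begin{proposition}\label{prop:choose}
Let $F_0$ be as in \eqref{eq:Fk}. If $M\in\Ab_{F_0}$, then there are outcomes $\eps_i$ such that $\sum_i(\eps_i-\mu_i)H_i\prec M$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:round} to $F_k$, $H_k$ and $\xi_k-\mu_k$ for $k=1,\dots,n$ in turn. This gives outcomes with $M-\sum_{i\le k}(\eps_i-\mu_i)H_i\in\Ab_{F_k}$ for each $k$. Finally, $\Ab_{F_n}$ is the positive definite cone.
\end{proof}

\section{Largest Root of the Expected Characteristic Polynomial}

We first prove the inequality \eqref{eq:dyson}.

\begin{proposition}\label{prop:dyson}
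Let $a_1,b_1,\dots,a_s,b_s\in\C^d$ and $F=\prod_{j=1}^s(1-\partial_{a_j}\partial_{b_j})\det$. Let $M\in\Ab_F$ and $G=G(M)$. For $w\in\C^d$, put $y_j=(w^*a_j)b_j-(w^*b_j)a_j$. Then
$$
w^*Mw\le w^*G^{-1}w+\sum_{j=1}^sy_j^*Gy_j .
$$
\end{proposition}

\begin{proof}
Here $\Omega_M=e^S$ with $S=\omega_M-\sum_j\omega_{a_j}\omega_{b_j}$. This form is HR by Lemma~\ref{lem:pairs} and Proposition~\ref{prop:HR}. Write $Q=Q_{\Omega_M}$. For $x\in\C^d$ we have $Q(\theta_x,\theta_x)=\partial_xF(M)$, so by polarization
\begin{equation}\label{eq:level0}
Q(\theta_x,\theta_y)=F(M)\,y^*Gx .
\end{equation}

Let $\iota$ be the antiderivation of $\Lambda$ with $\iota(dz_c)=0$ and $\iota(d\bar z_c)=w_c$. It satisfies $\iota\bar\theta_u=u^*w$ and $\iota\omega_N=-\ii\,\theta_{Nw}$. Define
$$
E=\ii\,\iota S=\theta_{Mw}-\sum_j\big((a_j^*w)\,\theta_{a_j}\omega_{b_j}+(b_j^*w)\,\theta_{b_j}\omega_{a_j}\big)\in\V_1 .
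$$
Since $\iota$ lowers degrees, $\int\iota(\cdot)=0$. For $\beta\in\V$ we have $\iota(\bar\beta e^S)=(\iota\bar\beta)e^S+(\iota S)\bar\beta e^S$. This gives the integration by parts formula
\begin{equation}\label{eq:parts}
Q(E,\beta)=\int(\iota\bar\beta)\,\Omega_M .
\end{equation}

Take first $\beta=\theta_y$. Then $Q(E,\theta_y)=F(M)\,y^*w$, which equals $Q(\theta_{G^{-1}w},\theta_y)$ by \eqref{eq:level0}. Hence $E-\theta_{G^{-1}w}\in P_1$. As $Q$ is negative definite on $P_1$,
\begin{equation}\label{eq:upper}
Q(E,E)\le Q(\theta_{G^{-1}w},\theta_{G^{-1}w})=F(M)\,w^*G^{-1}w .
\end{equation}

Now take $\beta=E$. For vectors $a,b$, put $p=a^*w$ and $q=b^*w$. Then $\iota(\bar\theta_a\omega_b)=p\,\omega_b-\ii q\,\theta_b\bar\theta_a$, and therefore
$$
\iota\big(\bar p\,\bar\theta_a\omega_b+\bar q\,\bar\theta_b\omega_a\big)
=|p|^2\omega_b+|q|^2\omega_a-\ii\bar pq\,\theta_b\bar\theta_a-\ii\bar qp\,\theta_a\bar\theta_b
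=\omega_{\bar pb-\bar qa}.
$$
So $\iota\bar E=w^*Mw-\sum_j\omega_{y_j}$, and \eqref{eq:parts} gives
$$
Q(E,E)=F(M)\Big(w^*Mw-\sum_jy_j^*Gy_j\Big).
$$
Compare this with \eqref{eq:upper} and divide by $F(M)>0$.
\end{proof}

\begin{proposition}\label{prop:root}
With $K$ as in \eqref{eq:K} and $F_0$ as in \eqref{eq:Fk}, we have $I+K\in\Ab_{F_0}$.
\end{proposition}

\begin{proof}
Take spectral decompositions $\tau_iH_i^+=\sum_ka_{ik}a_{ik}^*$ and $\tau_iH_i^-=\sum_lb_{il}b_{il}^*$. By Lemma~\ref{lem:pairs}, $F_0$ has the form required in Proposition~\ref{prop:dyson}, with one pair $(a_{ik},b_{il})$ for each triple $(i,k,l)$. The two vectors in each pair are orthogonal. So for every $w$,
\begin{equation}\label{eq:ysum}
\sum_j\|y_j\|^2=\sum_{i,k,l}\big(|w^*a_{ik}|^2\|b_{il}\|^2+|w^*b_{il}|^2\|a_{ik}\|^2\big)=w^*Kw .
\end{equation}

Suppose that $I+K\notin\Ab_{F_0}$. By Corollary~\ref{cor:mono}(a), the set of $x$ with $xI+K\in\Ab_{F_0}$ is then an interval $(x_0,\infty)$ with $x_0\ge1$, and $F_0(x_0I+K)=0$.

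For $x>x_0$ let $G_x=G(xI+K)$. This matrix is continuous in $x$. It tends to $0$ as $x\to\infty$, because $F_0(xI+K)$ has degree $d$ in $x$ and the derivatives of $F_0$ have smaller degree.

We claim that $\lambda_{\max}(G_x)\ne1$ for all $x>x_0$. Otherwise $G_x\preceq I$ and $G_xw=w$ for some unit vector $w$. Proposition~\ref{prop:dyson} and \eqref{eq:ysum} then give
$$
x+w^*Kw\le1+w^*Kw,
$$
which is false because $x>1$.

By continuity, $G_x\prec I$ for all $x>x_0$. Hence $\frac{d}{dx}\log F_0(xI+K)=\Tr G_x<d$ on this interval, and
$$
F_0(x_0I+K)\ge e^{-d}F_0\big((x_0+1)I+K\big)>0 .
$$
This is a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:order}]
Apply Proposition~\ref{prop:choose} with $M=I+K$, using Proposition~\ref{prop:root}.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
If $\sigma=0$, then for each $i$ either $u_i=0$ or $\xi_i$ is constant, and there is nothing to prove. Otherwise put $H_i=\sigma^{-1}\big(u_iu_i^*\oplus(-u_iu_i^*)\big)$. Each $H_i^\pm$ has rank at most one, and
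$$
K=\sigma^{-2}(V\oplus V)\preceq I,\qquad\text{where }V=\sum_i\tau_i^2(u_iu_i^*)^2 .
$$
Theorem~\ref{thm:order} gives outcomes with $\pm\sum_i(\eps_i-\mu_i)u_iu_i^*\prec2\sigma I$ for both signs.
\end{proof}

The same choice of $H_i$, with Proposition~\ref{prop:root} and Corollary~\ref{cor:mono}(a), shows that for $\sigma>0$ the polynomial \eqref{eq:KLSpoly} has no root in $[2\sigma,\infty)$.

\begin{proof}[Proof of Corollary~\ref{cor:rank}]
If $\sigma_1\sigma_2=0$, every summand vanishes. Otherwise put $\lambda=\sqrt{\sigma_1\sigma_2}$ and
$$
H_i=\frac1\lambda\begin{pmatrix}0&A_i\\A_i^*&0\end{pmatrix}.
$$
Then $\Tr H_i^\pm=\|A_i\|_1/\lambda$ and $\lambda|H_i|=(A_iA_i^*)^{1/2}\oplus(A_i^*A_i)^{1/2}$. So $K\preceq\frac{\sigma_1}{\sigma_2}I\oplus\frac{\sigma_2}{\sigma_1}I$. By Theorem~\ref{thm:order}, for some outcomes the matrix $X=\sum_i(\eps_i-\mu_i)A_i$ satisfies
$$
\begin{pmatrix}(1+\sigma_1/\sigma_2)I&-X/\lambda\\-X^*/\lambda&(1+\sigma_2/\sigma_1)I\end{pmatrix}\succ0 .
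$$
Hence $\|X\|^2<\lambda^2(1+\sigma_1/\sigma_2)(1+\sigma_2/\sigma_1)=(\sigma_1+\sigma_2)^2$.
\end{proof}

\begin{remark}
The argument also gives a bound adapted to each instance. Let $A_i=u_iu_i^*$ and $Z\succ0$, and apply Theorem~\ref{thm:order} to $H_i=Z^{1/2}A_iZ^{1/2}\oplus(-Z^{1/2}A_iZ^{1/2})$. We obtain outcomes with
$$
\pm\sum_i(\eps_i-\mu_i)A_i\prec Z^{-1}+\sum_i\tau_i^2A_iZA_i .
$$
If the supports are finite, it follows that some outcomes satisfy
$$
\Big\|\sum_i(\eps_i-\mu_i)A_i\Big\|\le\inf_{Z\succ0}\lambda_{\max}\Big(Z^{-1}+\sum_i\tau_i^2A_iZA_i\Big).
$$
By Lehner's formula \cite{Leh99}, the right side equals $\|\sum_i\tau_iA_i\otimes s_i\|$, where the $s_i$ are free standard semicircular elements. So the discrepancy of rank 1 matrices never exceeds the norm of their free model.
\end{remark}

\section{Optimality of the Constant}\label{sec:lower}

The example is a weighted tree, and the test vector is the usual one from the Alon--Boppana bound \cite{Nil91}.

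\begin{proposition}\label{prop:lower}
For every integer $t\ge2$ there are real vectors $v_i$ with $\sum_iv_iv_i^*=I$ and
$$
\|v_i\|^2\le\delta_t:=\frac{1+t^2}{t^2(t-1)^2},
$$
such that $\|\sum_i\eps_iv_iv_i^*\|\ge2t^2/(t+1)^3$ for all signs $\eps_i$.
\end{proposition}

\begin{proof}
Put $D=t^4$. Take the complete rooted tree of depth $t$ in which every vertex other than a leaf has $D$ children. Use one coordinate vector $e_x$ for each vertex $x$. Let the list $(u_i)$ consist of
\begin{itemize}
\item the vector $e_x+te_y$ for each edge with parent $x$ and child $y$,
\item $D$ copies of $e_x$ for each leaf $x$, and
\item the vector $te_r$, where $r$ is the root.
\end{itemize}
Let $J$ send $e_x$ to the sum of $e_y$ over the children $y$ of $x$. Its columns are orthogonal, so $\|J\|=\sqrt D=t^2$. We have
$$
T:=\sum_iu_iu_i^*=(D+t^2)I+t(J+J^*),\qquad\text{so}\qquad(t^2-t)^2I\preceq T\preceq(t^2+t)^2I .
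$$
The vectors $v_i=T^{-1/2}u_i$ therefore satisfy $\sum_iv_iv_i^*=I$ and $\|v_i\|^2\le\delta_t$.

Fix signs and let $X=\sum_i\eps_iu_iu_i^*$. For a vertex $x$ at depth $k$, let $f(x)$ be $D^{-k/2}$ times the product of the signs on the path from the root to $x$. Let $g(x)=(-1)^kf(x)$. Then $\|f\|^2=\|g\|^2=t+1$. The diagonal of $X$ contributes equally to $f^*Xf$ and $g^*Xg$, so
$$
f^*Xf-g^*Xg=4t\sum_{k=0}^{t-1}D^{k+1}\,D^{-k/2}\,D^{-(k+1)/2}=4t^4 .
$$
Hence $\|X\|\ge2t^4/(t+1)$, and
$$
\Big\|\sum_i\eps_iv_iv_i^*\Big\|=\|T^{-1/2}XT^{-1/2}\|\ge\frac{\|X\|}{\|T\|}\ge\frac{2t^2}{(t+1)^3}.\qedhere
$$
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:weaver} and of optimality in Theorem~\ref{thm:main}]
For uniform signs, a system as in Theorem~\ref{thm:MSS} has $\sigma^2\le\delta$. So the upper bound in Theorem~\ref{thm:main} gives $W(\delta)\le2\sqrt\delta$.

For small $\delta$, choose the least $t\ge2$ with $\delta_t\le\delta$. Then $\sqrt\delta=t^{-1}+O(t^{-2})$. The system of Proposition~\ref{prop:lower} has discrepancy at least $2t^{-1}-O(t^{-2})=2\sqrt\delta-O(\delta)$. Since its $\sigma$ is at most $\sqrt\delta$, no constant below $2$ works in Theorem~\ref{thm:main}.
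\end{proof}

\begin{thebibliography}{99}

\bibitem{AW14} C.~Akemann and N.~Weaver. A Lyapunov-type theorem from Kadison--Singer. \emph{Bull. Lond. Math. Soc.} 46, 2014.

\bibitem{BB08} J.~Borcea and P.~Br\"and\'en. Applications of stable polynomials to mixed determinants: Johnson's conjectures, unimodality, and symmetrized Fischer products. \emph{Duke Math. J.} 143, 2008.

\bibitem{BB10} J.~Borcea and P.~Br\"and\'en. Multivariate P\'olya--Schur classification problems in the Weyl algebra. \emph{Proc. Lond. Math. Soc.} 101, 2010.

\bibitem{Bow26} M.~Bownik. On Akemann--Weaver conjecture. \emph{Adv. Math.} 487, 2026. arXiv:2303.12954.

\bibitem{BCMS19} M.~Bownik, P.~Casazza, A.~Marcus and D.~Speegle. Improved bounds in Weaver and Feichtinger conjectures. \emph{J. Reine Angew. Math.} 749, 2019.

\bibitem{EJ26} E.~Ezeunala and H.~Jiang. Kadison--Singer in deterministic polynomial time. arXiv:2609.17266, 2026.

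\bibitem{HT05} U.~Haagerup and S.~Thorbj{\o}rnsen. A new application of random matrices: $\mathrm{Ext}(C^*_{\mathrm{red}}(F_2))$ is not a group. \emph{Ann. of Math.} 162, 2005.

\bibitem{HV07} J.~W.~Helton and V.~Vinnikov. Linear matrix inequality representation of sets. \emph{Comm. Pure Appl. Math.} 60, 2007.

\bibitem{Huh18} J.~Huh. Combinatorial applications of the Hodge--Riemann relations. arXiv:1711.11176.

\bibitem{JSS26} A.~Jadbabaie, A.~Saberi and S.~Sra. Kadison--Singer partitions and Bilu--Linial graph signings in polynomial time. arXiv:2609.23855, 2026.

\bibitem{Kat26} T.~Kathuria. A walk from free probability to matrix discrepancy II: Weaver's problem and the Kadison--Singer conjecture. arXiv:2609.18913, 2026.

\bibitem{KLS20} R.~Kyng, K.~Luh and Z.~Song. Four deviations suffice for rank 1 matrices. \emph{Adv. Math.} 375, 2020. arXiv:1901.06731.

\bibitem{Leh99} F.~Lehner. Computing norms of free operators with matrix coefficients. \emph{Amer. J. Math.} 121, 1999.

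\bibitem{LZ26} F.~Lin and H.~Zhou. Improved bounds for the Bilu--Linial conjecture via spectral recovery from mixed determinantal polynomials. arXiv:2609.15715, 2026.

\bibitem{MSS15} A.~Marcus, D.~Spielman and N.~Srivastava. Interlacing families II: Mixed characteristic polynomials and the Kadison--Singer problem. \emph{Ann. of Math.} 182, 2015.

\bibitem{Nil91} A.~Nilli. On the second eigenvalue of a graph. \emph{Discrete Math.} 91, 1991.

\bibitem{SY26} Song and Yue. Two standard deviations are necessary for the Kadison--Singer problem. 2026. Cited after \cite{Vag26}.

\bibitem{Spe85} J.~Spencer. Six standard deviations suffice. \emph{Trans. Amer. Math. Soc.} 289, 1985.

\bibitem{Tim98} V.~A.~Timorin. Mixed Hodge--Riemann bilinear relations in a linear context. \emph{Funct. Anal. Appl.} 32, 1998.

\bibitem{Tro12} J.~Tropp. User-friendly tail bounds for sums of random matrices. \emph{Found. Comput. Math.} 12, 2012.

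\bibitem{Vag26} D.~Vagnozzi. Hardness of algorithmic Kadison--Singer problem from approximate hypergraph colouring. arXiv:2611.27740, 2026.

\bibitem{Wag11} D.~Wagner. Multivariate stable polynomials: theory and applications. \emph{Bull. Amer. Math. Soc.} 48, 2011.

\bibitem{Wea04} N.~Weaver. The Kadison--Singer problem in discrepancy theory. \emph{Discrete Math.} 278, 2004.

\bibitem{XXZ} J.~Xie, Z.~Xu and Z.~Zhu. Upper and lower bounds for matrix discrepancy. arXiv:2006.12083.

\end{thebibliography}

\appendix

\section{Omitted Proofs}\label{sec:appendix}

\subsection{Proof of Lemma~\ref{lem:round} for arbitrary rank}

A polynomial with real coefficients is \emph{real stable} if it has no zero at which all variables have positive imaginary part. We use the following published results.

\begin{fact}\label{fact:stable}
\leavevmode
\begin{enumerate}
\item[(a)] If $B$ is Hermitian and $N_1,\dots,N_s$ are PSD, then $\det(B+\sum_jz_jN_j)$ is real stable or zero \cite[Proposition 2.4]{BB08}.
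\item[(b)] The operator $1-\partial/\partial z_j$ preserves real stability \cite[Corollary 3.8]{MSS15}. Setting a variable of a real stable polynomial to a real value gives a real stable polynomial or zero \cite[Lemma 2.4]{Wag11}.
\item[(c)] A real stable polynomial $p(y,z)$ of degree $r$ equals $\pm\det(yA+zB+C)$ for some real symmetric $r\times r$ matrices with $A,B\succeq0$. This is the Helton--Vinnikov theorem \cite{HV07} in the form of \cite[Theorem 1.13]{BB10}.
\end{enumerate}
\end{fact}

\begin{proof}[Proof of Lemma~\ref{lem:round}]
For $t\ge0$ put $F^{(t)}=\exp(-t\,\partial_{H^+}\partial_{H^-})F$. By Corollary~\ref{cor:mono}(c), $M$ is above the roots of $F^{(t)}$ for every $t\in[0,\tau^2]$. In particular $M\in\Ab_F$. By continuity there is $T>\tau^2$ such that
\begin{equation}\label{eq:T}
F^{(t)}(M)>0\qquad\text{for all }t\in[0,T].
\end{equation}

Let $p(y,z)=F(M+yH^++zH^-)$. It is positive for $y,z\ge0$ by Corollary~\ref{cor:mono}(a), and it is real stable by Fact~\ref{fact:stable}(a) and (b). If $p$ is constant, any outcome works. Otherwise let $r$ be its degree, and take $A,B,C$ as in Fact~\ref{fact:stable}(c).

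Since $p$ has degree $r$, the matrices $A$ and $B$ have no common kernel vector, so $A+B\succ0$. The matrix $C+x(A+B)$ is nonsingular for $x\ge0$ and positive definite for large $x$, so $C\succ0$. After a congruence we may therefore assume that
$$
p(y,z)=F(M)\det(I+yA+zB).
$$
In particular $F(M-sH)=F(M)\det(I-s(A-B))$. It suffices to find an outcome $s$ with $I-s(A-B)\succ0$, since $F$ is then positive on the segment from $M$ to $M-sH$.

Let $\lambda_+=\lambda_{\max}(A-B)$ and $\lambda_-=\lambda_{\max}(B-A)$. If $\lambda_+\le0$, any nonnegative outcome works. If $\lambda_-\le0$, any nonpositive outcome works. Such outcomes exist because $\E\zeta=0$. So assume that $\lambda_+,\lambda_->0$. We claim that
\begin{equation}\label{eq:claim}
T\lambda_+\lambda_-\le1 .
\end{equation}

Consider the admissible polynomial $D=e^{-T\partial_A\partial_B}\det$ on Hermitian $r\times r$ matrices. By homogeneity of the determinant and \eqref{eq:T},
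$$
D(xI)=x^r\,\frac{F^{(T/x^2)}(M)}{F(M)}>0\qquad\text{for }x\ge1 .
$$
Hence $I\in\Ab_D$.

Choose eigenvectors of $A-B$ for the eigenvalues $\lambda_+$ and $-\lambda_-$. Write $X'$ for the compression of a matrix $X$ to the plane they span, and let $\Pi$ be the orthogonal projection onto the complement of this plane. As a polynomial in $x$, $\det(X+x\Pi)$ has degree at most $r-2$, and its coefficient of $x^{r-2}$ is $\det X'$. So $D(I+x\Pi)$ has degree at most $r-2$, and its coefficient of $x^{r-2}$ is $1-T\kappa$, where
$$
\kappa=\partial_{A'}\partial_{B'}\det=\det A'+\det B'-\det(A'-B')\ge\lambda_+\lambda_- .
$$
By Corollary~\ref{cor:mono}(a), $D(I+x\Pi)>0$ for all $x\ge0$. Thus $1-T\kappa\ge0$, which proves \eqref{eq:claim}.

Since $\tau^2<T$, it follows that
$$
\E\big[(1-\lambda_+\zeta)(1+\lambda_-\zeta)\big]=1-\tau^2\lambda_+\lambda_->0 .
$$
So some outcome $s$ lies in $(-1/\lambda_-,1/\lambda_+)$, and for this outcome $I-s(A-B)\succ0$.
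\end{proof}

\end{document}
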